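\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{exm}[subsection]{Example}
\newtheorem{const}[subsection]{Construction}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HZ}{\mathbf{H}\mathbb{Z}}
\newcommand{\MGL}{\mathbf{MGL}}
\newcommand{\cB}{\mathcal{B}}
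\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHS}{\mathrm{SH}^{S^1}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Cof}{\mathrm{Cof}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Unstable absolute purity over Dedekind schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
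\begin{abstract}
We prove absolute purity in unstable motivic homotopy theory over a discrete valuation ring of mixed characteristic with perfect residue field. The result holds, with no prime inverted, for every simply connected cellular motivic space. Examples are the simply connected motivic spheres and the classifying spaces of split simply connected groups. We deduce unstable Gysin sequences, an unstable form of Quillen's localization sequence for number rings, and a complete obstruction to extending an oriented projective module across the special fiber.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cX$ be a pointed motivic space.
When $Z\subset X$ are both smooth over the base, the homotopy purity theorem \cite[Theorem 2.23 in \S 3]{MV} provides a fiber sequence of spaces
\begin{equation}
\label{intro.0}
\cX(\Th(\rN_Z X))\to \cX(X)\to \cX(X-Z).
\end{equation}
This is what allows one to study vector bundles on a smooth variety through its residue fields.
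It says nothing about the immersion $\Spec(\F_p)\to\Spec(\Z)$.

\

For $\P^1$-spectra, the extension of \eqref{intro.0} to regular schemes is D\'eglise's \emph{absolute purity} \cite{Deg}.
Park \cite[Theorems 3.4, 3.7]{Par} showed that it is equivalent to \emph{logarithmic absolute purity}, which computes the functor $i^*j_*$ along a boundary divisor.
Absolute purity holds for $K$-theory by Quillen \cite{Qui}, and for the rational sphere spectrum by \cite{DFJK}.
A recent theorem of Jin, recalled in \cite[\S 2.2]{CD}, gives it for the sphere spectrum away from the residue characteristics.
Over Dedekind schemes, it is known for motivic cohomology \cite{Spi}, \cite{FS} and for the $\eta$-inverted sphere spectrum \cite{Ron}.
Combined with the recent theorem of Bachmann-Hopkins \cite{BH}, these two results yield the case of the sphere spectrum over a discrete valuation ring, see Proposition \ref{stable.1}.

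\

All of these results are stable.
Vector bundles of a fixed rank and unimodular rows of a fixed length are governed instead by the spaces $B\SL_n$ and $\A^n-0$, to which the stable results do not apply.
One reason is that restriction to the special fiber does not commute with $\Gm$-loops before stabilization, see Remark \ref{main.5}.
In this paper we prove absolute purity for such spaces.

Let $O$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$ of characteristic $0$, and perfect residue field $k$ of characteristic $p>0$.
Let $i$ and $j$ be the inclusions of the closed point and of the generic point.

\begin{df}
\label{intro.1}
A motivic space or motivic $S^1$-spectrum $\cX$ over $O$ is \emph{pure} if the morphisms
\[
(i^*\cX)^{\Gm}\longleftarrow i^*(\cX^{\Gm})\longrightarrow i^*j_*j^*\cX
\]
are isomorphisms.
Here $(-)^{\Gm}$ denotes the free $\Gm$-loop space, the left morphism is base change, and the right morphism is evaluation at $\pi\in \Gm(K)$.
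In this case we obtain a \emph{specialization morphism}
\[
\mathrm{sp}\colon \cX(X_K)\to \cX(X_k\times \Gm)
\]
for every smooth $O$-scheme $X$.
\end{df}

The space $(i^*\cX)^{\Gm}$ plays the role of the value of $\cX$ on the standard log point, so this is an unstable counterpart of logarithmic absolute purity.

We call a pointed motivic space \emph{simply connected cellular} if it is the motivic localization of a simply connected Nisnevich sheaf, and its $S^1$-suspension spectrum belongs to the localizing subcategory generated by the spheres $\Gm^{\wedge w}$, $w\geq 0$.
This class contains $S^a\wedge \Gm^{\wedge b}$ for $a\geq 2$, and $BG$ for every split semisimple simply connected group $G$, see Example \ref{main.2}.

\begin{thm}
\label{intro.2}
Every cellular motivic $S^1$-spectrum over $O$ is pure.
Every simply connected cellular motivic space $\cX$ over $O$ is pure, and for every smooth $O$-scheme $X$ the square of spaces
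\begin{equation}
\label{intro.2.1}
\begin{tikzcd}
\cX(X)\ar[d]\ar[r]&\cX(X_K)\ar[d,"\mathrm{sp}"]
\\
\cX(X_k)\ar[r]&\cX(X_k\times \Gm)
\end{tikzcd}
\end{equation}
is cartesian.
\end{thm}
\begin{proof}
See Theorem \ref{stable.6} for spectra and Theorem \ref{main.1} for spaces.
\end{proof}

Thus, as far as $\cX$ can tell, $X$ is glued from its two fibers along the punctured normal bundle of $X_k$.

\begin{thm}[See Corollaries \ref{main.3}, \ref{main.4}, and \ref{main.6}]
\label{intro.3}
The following hold.
\begin{enumerate}
\item[\textup{(1)}] Let $\cX$ and $X$ be as above, and let $Z$ be a smooth closed subscheme of $X_k$. Then there is a Gysin sequence \eqref{intro.0}.
\item[\textup{(2)}] Let $R$ be the ring of integers of a number field $F$, and let $G$ be a split semisimple simply connected group with affine Grassmannian $\Gr_G$. Then the associated motivic spaces form a fiber sequence
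\[
{\prod_{\fp}}'\,\Gr_G(R/\fp)\to BG(R)\to BG(F).
\]
There is a similar sequence for every simply connected motivic sphere.
\item[\textup{(3)}] Let $A$ be a smooth $O$-algebra. An oriented projective $A[1/\pi]$-module of rank $n\geq 2$ extends to $A$ if and only if its specialization, an oriented projective $(A/\pi)[t^{\pm 1}]$-module, is extended from $A/\pi$.
\end{enumerate}
\end{thm}

For $G=\SL_n$, part (2) is a localization sequence for the unstable Karoubi-Villamayor $K$-groups, valid in every rank and every degree.

\

The proof has two ingredients.
In \S \ref{loops}, we construct a James filtration on $\Omega_{\Gm}(\A^{q+1}-0)$ over $O$, whose graded pieces are stably the spheres $T^{mq}$.
The construction stratifies tuples of polynomials by their greatest common divisor, an idea taken from Segal's work on rational functions \cite{Seg}.
Over fields, these loop spaces have been studied through affine Grassmannians in \cite{Bac}, \cite{ABH}, and \cite{BH}.
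In \S \ref{stable}, we combine the filtration with the Goodwillie tower.
This shows that the lowest homotopy sheaf measuring the failure of purity is unchanged by $\Gm$-suspension, so it vanishes by stable purity.

\

The preprints \cite{BH} and \cite{Ron} enter only through Proposition \ref{stable.1}, and resolution of singularities is not used.
Our results cover unramified regular rings, see Remark \ref{main.5}.
We do not treat arbitrary immersions of ramified regular schemes.

\subsection*{Notation and conventions}

Sheaves are Nisnevich sheaves on smooth schemes of finite type, evaluated on limits of such schemes by taking colimits.
Connectivity always refers to homotopy sheaves.
For a sheaf $\cX$ over $O$, we write $i^*\cX$ and $j^*\cX$ for the pullbacks of $L\cX$, and $\cX(Y):=(i^*\cX)(Y)$ for a $k$-scheme $Y$.
We also use the following symbols.

\medskip

\begin{tabular}{l|l}
$\rH(S)$, $\SHS(S)$, $\SH(S)$ & motivic spaces, $S^1$-spectra, and $\P^1$-spectra
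\\
$L$ & the motivic localization functor
\\
$\Sigma^\infty$, $\Omega^\infty$ & stabilization with respect to $S^1$, and its right adjoint
\\
$T$ & $\A^1/\Gm\simeq S^1\wedge \Gm$
\\
$E_w$ & $\Sigma^\infty \Gm^{\wedge w}\in \SHS(S)$
\\
$\cC^w$ & the localizing subcategory generated by $E_v$, $v\geq w$
\\
$\cC^w_{\geq n}$ & the closure of $\{\Sigma^nE_v\}_{v\geq w}$ under colimits and extensions
\end{tabular}

\medskip

\noindent
An $S^1$-spectrum is \emph{cellular} if it belongs to $\cC^0$.
A \emph{stable equivalence} is a morphism that becomes an isomorphism in $\SHS(S)$.

\section{Connectivity over a discrete valuation ring}
\label{conn}

Here we show that the Goodwillie tower of a simply connected cellular space converges over $O$, and that it remains convergent after applying the functors in Definition \ref{intro.1}.

Over $\kappa=K$ or $k$, we use the following theorems of Morel, see \cite[\S 6]{Mor05} and \cite[Chapters 3, 6]{Mor12}.
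\begin{enumerate}
\item[(M1)] The functor $L$ preserves connectivity of spaces and spectra.
The truncations of a connected motivic space, or of an object of $\SHS(\kappa)$, are $\A^1$-invariant.
The homotopy sheaves of an object of $\SHS(\kappa)$ inject into their generic stalks.
A motivic space is connected if its values on finitely generated extension fields are connected.
\item[(M2)] If $G$ is a connected group object of $\rH(\kappa)$, then the sheaf $BG$ is $\A^1$-invariant.
The Hurewicz theorem holds, so a stable equivalence of simply connected motivic spaces is an isomorphism.
\item[(M3)] The functor $\Omega_{\Gm}$ preserves connected spaces. On these and on spectra, it acts on homotopy sheaves by the contraction $M\mapsto M_{-1}$.
\item[(M4)] For $w\geq 1$, we have $\pi_0E_w\simeq \KMW_w\simeq (\KMW_{w+1})_{-1}$. The values of this sheaf on fields are generated by the symbols $[u_1]\cdots[u_w]$.
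\end{enumerate}

We also use the localization theorem \cite[Theorem 2.21 in \S 3]{MV}.
It implies that a pointed motivic space $\cY$ over $O$ with $j^*\cY\simeq *$ satisfies $\cY\simeq i_*i^*\cY$.
For a pointed motivic space or a spectrum $\cY$, we thus have $i_*i^!\cY\simeq\fib(\cY\to j_*j^*\cY)$.
The functor $i^!$ commutes with limits, $\Omega^\infty$, and $\Omega_{\Gm}$.
On spectra there is a cofiber sequence $j_!j^*\to \id\to i_*i^*$, and the functors $j_*$, $i^!$, and $\Omega_{\Gm}$ preserve colimits.

\begin{df}
A \emph{test ring} is the henselization $O'$ of a smooth $O$-scheme at a generic point of its special fiber.
We write $K'$ and $k'$ for its fraction field and residue field.
Every finitely generated extension of $k$ occurs as some $k'$.

A pointed sheaf $\cB$ over $O$ is \emph{generically simply connected} if it is connected and $\cB(O')$ is simply connected for every test ring $O'$.
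An object $E\in \SHS(O)$ is \emph{fiberwise $n$-connective} if $i^*E$ and $j^*E$ are $n$-connective.
\end{df}

The next lemma is proved by a standard effacement argument, compare \cite{CTHK} and \cite{SS}.

\begin{lem}
\label{conn.1}
If $F\in \SHS(K)$ is connective, then so is $j_*F$.
\end{lem}
\begin{proof}
Let $X$ be smooth affine over $O$ of relative dimension $d$, with $X$ and $X_k$ irreducible.
Given $x\in X_k$ and $\alpha\in \pi_n(j_*F)(X)$ with $n<0$, we must show that $\alpha$ vanishes on the henselization at $x$.
It vanishes on the function field, so it is supported on a hypersurface $Z$ not containing $X_k$.
We may assume $x\in Z$.

Apply Gabber's presentation lemma \cite{CTHK}, \cite{HK} to $(X_k,Z_k,x)$, and lift the coordinates.
After shrinking $X$, we obtain an \'etale morphism $(\psi,t)\colon X\to \A^{d-1}\times \A^1$ with trivial residue extension at $x$, such that $\psi|_Z$ is quasi-finite at $x$.
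Base change to the henselization $B$ of $\A^{d-1}$ at $\psi(x)$.
The connected component $Z_0$ of $Z_B$ through $x$ is then local and finite over $B$, and it embeds in $\A^1_B$ by Nakayama's lemma.
After shrinking $X_B$ around $Z_0$, excision shows that $\alpha$ is the pullback of a class on $\A^1_B$ supported on $Z_0$.
That class extends to $\P^1_B$ and vanishes at $\infty$.
By $\A^1$-invariance on the two charts, it vanishes at $1$, and hence on $\A^1_B$.
\end{proof}

\begin{lem}
\label{conn.2}
Let $E\in \SHS(O)$ be fiberwise connective.
\begin{enumerate}
\item[\textup{(1)}] For every $r\geq 0$, the objects $i^!E$, $\Omega_{\Gm}^rE$, $i^*\Omega_{\Gm}^rE$, and the spectrum $(\Omega_{\Gm}^rE)(O)$ are $(-1)$-connective.
\item[\textup{(2)}] If $E$ is cellular, then $E(O')$ is connective for every test ring $O'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Over a base of dimension $1$, the functor $L$ lowers the connectivity of spectra by at most $1$, see \cite{SS} and \cite{Dru}.
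Hence $j_!j^*E$ is $(-1)$-connective, and so is $E$.
It follows that $(i^!E)(k')=\fib(E(O')\to E(K'))$ is $(-1)$-connective for all $O'$, so $i^!E$ is $(-1)$-connective by (M1).
For the other claims, apply (M3) and Lemma \ref{conn.1} to the fiber sequence
\[
i_*\Omega_{\Gm}^ri^!E\to \Omega_{\Gm}^rE\to j_*\Omega_{\Gm}^rj^*E.
\]

(2) Set $F:=j^*E$. It suffices to show that
\[
(j_!F)(O')\simeq \fib\big(F(K')\to (i^*j_*F)(k')\big)
\]
is connective.
We first observe that $F\in \cC^0_{\geq 0}$.
Indeed, the cofiber of the coreflection of $F$ onto $\cC^0_{\geq 0}$ receives no nonzero map from $\Sigma^aE_w$ for $a\geq 0$.
It receives none for $a<0$ by (M3).
Being cellular, it is zero.
So we may assume $F=E_w$.
By Lemma \ref{conn.1}, we only need to show that $\pi_0F(K')\to \pi_0(i^*j_*F)(k')$ is surjective.

Let $F_0$ be the sum over $n\in \Z^w$ of the unlocalized suspension spectra of $(\Gm^{w})_+$.
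Map it to $j_*F$ by $u\mapsto (u_1\pi^{n_1},\ldots,u_w\pi^{n_w})$.
The cofiber $C$ is a connective sheaf, and $\pi_0C(O')=0$ for all $O'$ by (M4).
Since $N:=\pi_0i^*C$ injects into its generic stalks, the canonical map $C\to i_*N$ is zero.
Hence $N=0$, and $\pi_0(i^*F_0)(k')$ surjects onto $\pi_0(i^*j_*F)(k')$.
By (M4), the former group is generated by $k'$-points of $\Gm^{w}$, and these lift to $O'$.
\end{proof}

\begin{lem}
\label{conn.3}
Let $x$ be $i$ or $j$, and regard $x^*$ as a functor on sheaves over $O$.
\begin{enumerate}
\item[\textup{(1)}] The functor $x^*$ preserves a fiber sequence $\cF\to \cY\to \cB$ of pointed sheaves if $\cB$ is simply connected. For $x=i$, it is enough that $\cB$ be generically simply connected.
\item[\textup{(2)}] If $D$ is a $1$-connective sheaf of spectra, then $x^*\Omega^\infty D\simeq \Omega^\infty x^*D$.
\item[\textup{(3)}] If a morphism $f$ of connected sheaves is an isomorphism on $m$-truncations, then so is $x^*f$.
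\item[\textup{(4)}] Let $f\colon \cY\to \cB$ be a morphism of pointed motivic spaces with $\cB$ generically simply connected. If $i^*f$ and $j^*f$ are isomorphisms, then so is $f$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The functor $x^*$ preserves colimits and finite products.
Hence $G:=x^*\Omega\cB$ is a group, and $x^*\cY\to x^*\cB$ is the motivic localization of $(x^*\cF)_{hG}\to BG$.
The group $G$ is connected.
This is clear if $\cB$ is simply connected.
For $x=i$, every $k'$-point of a smooth $O$-scheme lifts to $O'$, so $\pi_1\cB(O')\to \pi_0G(k')$ is surjective and (M1) applies.
By (M2), $BG$ is $\A^1$-invariant.
The fibers of $(x^*\cF)_{hG}\to BG$ are locally isomorphic to $x^*\cF$, so $(x^*\cF)_{hG}$ is $\A^1$-invariant as well.

(2) By (1), the spaces $x^*\Omega^\infty\Sigma^nD$, $n\geq 0$, form an $\Omega$-spectrum.

(3) The right adjoint $x_*$ preserves $m$-truncated objects.
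So $x^*f$ induces an isomorphism on maps into $m$-truncated motivic spaces.
By (M1), the $m$-truncations of its source and target are such spaces.

(4) The fiber $\cF$ of $f$ satisfies $j^*\cF\simeq *$, and $i^*\cF\simeq *$ by (1).
Hence $\cF\simeq *$, which suffices since $\cB$ is connected.
\end{proof}

\begin{const}
\label{conn.4}
Recall the Goodwillie tower $\{P_n\}$ of the identity functor on pointed spaces \cite{Goo}.
The functors $P_n$ preserve filtered colimits, $P_1=\Omega^\infty\Sigma^\infty$, and there are natural fiber sequences
\[
P_nY\to P_{n-1}Y\to \Omega^\infty\Sigma\big(\partial_n\wedge (\Sigma^\infty Y)^{\wedge n}\big)_{h\Sigma_n},
\qquad n\geq 2.
\]
The spectrum $\partial_n$ is a finite sum of copies of $S^{1-n}$ by \cite{Joh}.
For simply connected $Y$, the tower converges to $Y$.

Let $\cX$ be a pointed simply connected sheaf over $O$.
Applying $P_n$ objectwise and sheafifying, we obtain a tower $P_n\cX$ with the same properties on stalks.
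We set
\[
\cT_n:=LP_n\cX,
\qquad
D_n:=\big(\partial_n\wedge (\Sigma^\infty\cX)^{\wedge n}\big)_{h\Sigma_n}\in \SHS(O).
\]
Then $D_n$ is fiberwise $(n+1)$-connective.
If $\Sigma^\infty\cX$ is cellular, so is $D_n$.
If $\Sigma^\infty\cX\in \cC^w_{\geq m}$, then $D_n\in \cC^w_{\geq n(m-1)+1}$.
\end{const}

\begin{prop}
\label{conn.5}
With this notation, assume that $\Sigma^\infty\cX$ is cellular.
\begin{enumerate}
\item[\textup{(1)}] We have $\cT_1\simeq \Omega^\infty D_1$, $L\cX\simeq \lim_n\cT_n$, and fiber sequences $\cT_n\to \cT_{n-1}\to \Omega^\infty\Sigma D_n$.
\item[\textup{(2)}] Let $\Phi$ be one of $\id$, $\Omega_{\Gm}$, $(-)^{\Gm}$, and $j_*j^*$.
If $\Sigma^\infty\cX$ is fiberwise $3$-connective, we also allow $\Phi=\Omega_T$.
Then we have $i^*\Phi\cT_1\simeq \Omega^\infty i^*\Phi D_1$, $i^*\Phi L\cX\simeq \lim_n i^*\Phi\cT_n$, and fiber sequences
\[
i^*\Phi\cT_n\to i^*\Phi\cT_{n-1}\to \Omega^\infty\Sigma\, i^*\Phi D_n.
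\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma \ref{conn.2}, $D_n$ is $n$-connective and $\Omega^\infty D_1$ is generically simply connected.
Let $D$ be the unlocalized version of $D_1$, or of $\Sigma D_n$ with $n\geq 2$.
The map $L\Omega^\infty D\to \Omega^\infty LD$ is an isomorphism on both fibers by Lemma \ref{conn.3}(2).
So it is an isomorphism by Lemma \ref{conn.3}(4).

Next consider $\cT_n\to \fib(\cT_{n-1}\to \Omega^\infty\Sigma D_n)$.
Its target is generically simply connected by induction on $n$, and it is an isomorphism on both fibers by Lemma \ref{conn.3}(1).
So it is an isomorphism too.

Set $\cT_\infty:=\lim_n\cT_n$.
The Nisnevich topos of a smooth scheme has finite homotopy dimension.
Hence, for fixed $m$ and large $n$, the map $\cT_\infty\to \cT_n$ is an isomorphism on $m$-truncations.
In particular, $\cT_\infty$ is generically simply connected.
The map $\cX\to P_n\cX$ is also an isomorphism on $m$-truncations for large $n$.
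By Lemma \ref{conn.3}(3), $L\cX\to \cT_\infty$ is an isomorphism on both fibers, and Lemma \ref{conn.3}(4) applies.

(2) The functor $\Phi$ commutes with limits and with $\Omega^\infty$.
By Lemmas \ref{conn.1} and \ref{conn.2}, $\Phi D_n$ is $n$-connective.
Now apply Lemma \ref{conn.3}(1)--(3) to the tower $\Phi\cT_n$.
\end{proof}

\section{\texorpdfstring{$\Gm$}{Gm}-loops of spheres}
\label{loops}

Fix $q\geq 2$, and let $S$ be one of $O$, $K$, and $k$.
This section gives a stable cell structure on
\[
\cW_S:=\Omega_{\Gm}L(\A^{q+1}_S-0),
\]
where the base point is $e_1=(1,0,\ldots,0)$.

We use the theorem of Lindel and Popescu \cite{Lin}, \cite{Pop}: if $U$ is smooth affine over $S$, then vector bundles on $U\times \A^n$ are extended from $U$.
Writing a sheaf as a colimit of smooth affine schemes, we deduce the following.
\begin{enumerate}
\item[(H)] If $\xi$ is a vector bundle on $Y\times \A^1$ for a sheaf $Y$, then $\Th(\xi|_{Y\times\{a\}})\to \Th(\xi)$ is a motivic equivalence for $a=0,1$.
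\end{enumerate}

We identify a subset $C$ of a smooth scheme $V$ with the sheaf of morphisms to $V$ whose image lies in $C$.
For a locally closed $Z\subset V$, choose an open $U$ in which $Z$ is closed, and set
\[
\Cof_Z(C):=(C\cap U)/((C\cap U)-Z).
\]
A Nisnevich square remains cocartesian after pullback along $C\to V$.
Hence $\Cof_Z(C)$ depends only on an \'etale neighborhood of $Z$, and it satisfies Mayer-Vietoris for open covers of $Z$.

\begin{const}
\label{loops.1}
Let $V_m\simeq \A^{m(q+1)}$ be the scheme of tuples $F=(P,Q)$ of polynomials in $x$, where $P$ is monic of degree $m$ and $Q=(Q_1,\ldots,Q_q)$ has degree $<m$.
At every point of $V_m$, we have the monic polynomial $\gcd(F)$.
For $\Lambda\subset\{0,-1\}$, let $V_m^\Lambda$ be the subset where all roots of $\gcd(F)$ lie in $\Lambda$.
We set
\[
Y_m:=V_m^{\{0\}},\qquad Y_m':=V_m^{\{-1\}},\qquad J_m:=V_m^{\{0,-1\}}.
\]
The subset $V_m^\emptyset$ is open.
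The homotopy $\lambda^mF(x/\lambda)$ contracts $Y_m$ to the point $o:=x^me_1$.
The involution $F(x)\mapsto (-1)^mF(-1-x)$ exchanges $Y_m$ and $Y_m'$.
So $Y_m'$ contracts to $(x+1)^me_1$.
Finally, we set
\[
J:=\colim\big(J_0\xrightarrow{x+1}J_1\xrightarrow{x}J_2\xrightarrow{x+1}J_3\xrightarrow{x}\cdots\big).
\]
\end{const}

\begin{lem}
\label{loops.2}
There is a motivic equivalence $J\to \cW_S$, compatible with the base change morphisms.
\end{lem}
\begin{proof}
The function $x/(x+1)$ identifies $(\P^1-\{0,-1\},\infty)$ with $(\Gm,1)$.
Dividing $F\in J_m$ by $x^{\lfloor m/2\rfloor}(x+1)^{\lceil m/2\rceil}$ then identifies $J$ with the sheaf of pointed morphisms of schemes from $\Gm$ to $\cS:=\A^{q+1}-0$.
This defines the map.

For smooth affine $U$, we have $(L\cS)(U)\simeq \Sing\,\cS(U):=|\cS(U\times\Delta^\bullet)|$ by \cite[\S 4.2]{AHW}.
So it suffices to show that the strict fiber $J(U\times\Delta^\bullet)$ of
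\[
\cS(U\times \Gm\times\Delta^\bullet)\to \cS(U\times\Delta^\bullet)
\]
is also its homotopy fiber.
This map is equivariant for $\Gamma:=\SL_{q+1}(U\times\Delta^\bullet)$.
By Lindel-Popescu, a unimodular row on $U\times\Delta^n$ is completable as soon as it is completable at one vertex.
Hence the orbit $\Gamma/\Gamma_{e_1}$ is a union of components.
Over this orbit, the map is the associated bundle $\Gamma\times^{\Gamma_{e_1}}J(U\times\Delta^\bullet)\to \Gamma/\Gamma_{e_1}$, which is a Kan fibration.
\end{proof}

\begin{const}
\label{loops.3}
Let $V_n^\circ\subset V_n$ be the open subscheme where $F(0)\neq 0$.
For $0\leq e\leq m$, the locally closed subscheme $Z_e:=x^eV_{m-e}^\circ$ of $V_m$ is the locus where $\gcd(F)$ vanishes to order exactly $e$ at $0$.

Consider the affine bundle over $V^\circ_{m-e}$ of pairs $(F',\ell)$, where $\ell$ is a linear form on $\cO^{q+1}$ with $\ell(F'(0))=1$.
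Over it, consider the vector bundle of polynomials $Q$ of degree $<e$ with coefficients in $\ker\ell$.
This is the pullback of the rank $eq$ bundle
\[
\xi_e:=\big(\cO^{q+1}/\cO\cdot F'(0)\big)^{\oplus e}
\]
on $V_{m-e}^\circ$.
We map its total space to $V_m$ by
\[
\nu(F',\ell,Q):=x^eF'+\ell(F')Q.
\]
We have $\ell(\nu)=x^e\ell(F')$, and $\ell(F')\equiv 1$ modulo $x$.
The Chinese remainder theorem gives
\begin{equation}
\label{loops.3.1}
\cO[x]/(\nu)\simeq \cO[x]/(x^e,Q)\times \cO[x]/(F').
\end{equation}
Hence for $\Lambda\subset\{-1\}$, we obtain a morphism of pointed motivic spaces
\[
\nu\colon \Th(\xi_e|_{V_{m-e}^\Lambda})\to \Cof_{Z_e}(V_m^{\Lambda\cup\{0\}}).
\]
For $m=e$ and $\Lambda=\emptyset$, this is the map
\[
\iota_e\colon T^{eq}\to Y_e/(Y_e-o),\qquad Q\mapsto (x^e,Q).
\]
\end{const}

\begin{lem}
\label{loops.4}
The morphism $\nu$ is a stable equivalence for all $e\leq m$ and $\Lambda\subset\{-1\}$.
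\end{lem}
\begin{proof}
\emph{Step 1. If $\iota_e$ is a stable equivalence, then so is $\nu$, for this $e$ and all $m$ and $\Lambda$.}

By Mayer-Vietoris, we may restrict to a small open subset $U$ of $V_{m-e}^\circ$.
Write $F'=(P',Q')$.
Using the linear automorphisms $(P,Q)\mapsto (P+Q_r,Q)$, we may assume that $P'(0)$ is invertible on $U$.
Consider the addition of rational functions
\[
\mu\colon V_e\times U\to V_m,\qquad ((P,Q),(P',Q'))\mapsto (PP',P'Q+PQ').
\]
We restrict it to the neighborhood of $\{o\}\times U$ where $P$ is prime to $(x+1)P'$.
There $\mu$ is \'etale, since multiplication of coprime monic polynomials is \'etale and partial fraction decompositions are unique.
Moreover $\gcd$ is multiplicative there.
So the preimage of $V_m^{\Lambda\cup\{0\}}$ is cut out by $Y_e\times (U\cap V_{m-e}^\Lambda)$.

The map $\mu$ sends $\{o\}\times U$ isomorphically onto $x^eU$.
Removing the other components of $\mu^{-1}(x^eU)$, we obtain an \'etale neighborhood of $x^eU$.
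Therefore
\[
\Cof_{x^eU}(V_m^{\Lambda\cup\{0\}})\simeq Y_e/(Y_e-o)\wedge (U\cap V_{m-e}^\Lambda)_+.
\]
Over $U$ we can take for $\ell$ the first coordinate divided by $P'(0)$.
Up to rescaling $Q$ by this unit, $\nu$ then becomes $\iota_e\wedge \id$.

\emph{Step 2. The map $\iota_m$ is a stable equivalence.}

We argue by induction on $m$, the case $m=0$ being trivial.
Filter $V_m$ and $Y_m$ by the open subsets $\{\deg\gcd\leq e\}$.
The $e$th stratum $S_e$ of $V_m$ is the subscheme where $\cO[x]/(F)$ is locally free of rank $e$.
Multiplication identifies it with $M_e\times V_{m-e}^\emptyset$, where $M_e\simeq \A^e$ is the scheme of monic polynomials of degree $e$.
So $S_e$ is smooth of codimension $eq$.
Consider the composite
\[
\Th(\xi_e|_{V^\emptyset_{m-e}})\xrightarrow{\nu}\Cof_{Z_e}(Y_m)=\Cof_{S_e}(Y_m)\to \Cof_{S_e}(V_m).
\]
By \eqref{loops.3.1}, over $V^\emptyset_{m-e}$ the scheme-theoretic preimage of $S_e$ under $\nu$ is the zero section, which also has codimension $eq$.
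So $\nu$ is transversal to $S_e$.
By homotopy purity, the composite is isomorphic to the inclusion
\[
\Th\big(\rN_{S_e}V_m|_{\{x^e\}\times V^\emptyset_{m-e}}\big)\to \Th(\rN_{S_e}V_m).
\]
This is a motivic equivalence by (H).

For $e<m$, Step 1 and induction now show that $\Cof_{S_e}(Y_m)\to \Cof_{S_e}(V_m)$ is a stable equivalence.
Since $Y_m$ and $V_m$ are both contractible, the same follows for the remaining graded piece $e=m$.
Hence $\iota_m$ is a stable equivalence.
\end{proof}

Let $u\colon T^q\to \cW_S$ be adjoint to the standard equivalence $\Gm\wedge T^q\simeq \A^{q+1}-0$.

\begin{thm}
\label{loops.5}
Let $q\geq 2$.
\begin{enumerate}
\item[\textup{(1)}] The spectrum $\Sigma^\infty\cW_S$ has an exhaustive increasing filtration with graded pieces $\Sigma^\infty T^{mq}$, $m\geq 1$.
\item[\textup{(2)}] The base change morphism $i^*\cW_O\to \cW_k$ is an isomorphism of motivic spaces.
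\item[\textup{(3)}] The cofiber of $\Sigma^\infty u\colon \Sigma^\infty T^q\to \Sigma^\infty\cW_O$ belongs to $\cC^{2q}_{\geq 2q}$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Consider the multiplication map $x+1\colon J_{m-1}\to J_m$, and filter both sides by the order of $\gcd(F)$ at $0$.
We have $(x+1)\nu(F',\ell,Q)=\nu((x+1)F',\ell,Q)$.
By Lemma \ref{loops.4}, the map on the $e$th graded pieces for $e<m$ is therefore stably
\[
\Th(\xi_e|_{Y'_{m-1-e}})\to \Th(\xi_e|_{Y'_{m-e}}).
\]
Apply (H) to the contraction of $Y_n'$.
This identifies each side with the Thom space of the fiber at $(x+1)^ne_1$, so the map is an equivalence.
The cofiber of $J_{m-1}\to J_m$ is thus stably the $m$th graded piece, which is $T^{mq}$.
The involution of Construction \ref{loops.1} gives the same result for multiplication by $x$.
Since $J_0=*$, Lemma \ref{loops.2} proves (1).

(2) The identifications in (1) are induced by the maps $Q\mapsto (x^m,Q)$ and their images under the involution.
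These are compatible with base change, so $i^*\cW_O\to \cW_k$ is a stable equivalence.
The target is simply connected by (M3).
By (M2), it remains to show that the source is simply connected.

Apply Proposition \ref{conn.5} to $S^q\wedge\Gm^{\wedge q+1}$ and $\Phi=\Omega_{\Gm}$.
Since $i^*\Omega_{\Gm}D_n$ is $n$-connective, $i^*\cW_O$ is connected, and $i^*\cW_O\to \Omega^\infty i^*\Omega_{\Gm}D_1$ is an isomorphism on $\pi_1$.
This map factors through $\Omega^\infty\Sigma^\infty i^*\cW_O\simeq \Omega^\infty\Sigma^\infty\cW_k$, which is simply connected.
So $\pi_1(i^*\cW_O)=0$.

(3) The cofiber $C$ of $\Sigma^\infty J_1\to \Sigma^\infty\cW_O$ lies in $\cC^{2q}_{\geq 2q}$ by (1).
By Lemma \ref{conn.2}(1), we have $[\Sigma^\infty T^q,C]=\pi_q(\Omega^q_{\Gm}C)(O)=0$, because $q<2q-1$.
So $\Sigma^\infty u$ lifts to a map $f\colon \Sigma^\infty T^q\to \Sigma^\infty J_1\simeq \Sigma^\infty T^q$.
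Over $K$ and over $k$, the map $u$ is an isomorphism on $\pi_q$ by (M2)--(M4), and hence so is $f$.
Over these fields, (M3) identifies $[E_q,E_q]$ with the endomorphisms of $\pi_0E_q$.
Thus $f$ is an isomorphism on both fibers, so it is an isomorphism.
\end{proof}

\section{Purity for \texorpdfstring{$S^1$}{S1}-spectra}
\label{stable}

We now pass from $\P^1$-spectra to $S^1$-spectra.
The weights $w\geq 3$ are handled by Theorem \ref{loops.5}, and the remaining weights by Quillen's d\'evissage theorem.

The section $\pi$ of $\A^1$ induces a map $\Spec(O)_+/\Spec(K)_+\to T$.
Let $\Pi$ be its cofiber.
For a pointed motivic space or an $S^1$-spectrum $\cY$ over $O$, this map induces $\Omega_T\cY\to i_*i^!\cY$.
We set
\[
\beta(\cY):=\fib(i^*\Omega_{\Gm}\cY\to \Omega_{\Gm}i^*\cY),
\qquad
\delta(\cY):=\fib(i^*\Omega_T\cY\to i^!\cY).
\]
On spectra, both functors preserve colimits, and $\delta(E)\simeq i^*\iHom(\Pi,E)$.
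The cofibers of $E\to E^{\Gm}$ and $E\to j_*j^*E$ are $\Sigma\Omega_TE$ and $\Sigma i_*i^!E$.
Hence a spectrum $E$ is pure if and only if $\beta(E)=\delta(E)=0$.

For spaces and for spectra, base change gives a natural map $\delta(\Omega_{\Gm}\cY)\to \Omega_{\Gm}\delta(\cY)$.
We obtain the \emph{suspension map}
\[
\sigma\colon \delta(\cY)\to \delta(\Omega_{\Gm}(\Gm\wedge \cY))\to \Omega_{\Gm}\delta(\Gm\wedge\cY).
\]
It commutes with the natural map $\delta(\cY)\to \Omega^\infty\delta(\Sigma^\infty\cY)$.

The next statement is absolute purity for the sphere spectrum over $O$.
It follows formally from the results cited in its proof, and we claim no originality for it.

\begin{prop}
\label{stable.1}
For every $w\geq 0$, the colimit $\colim_r\Omega^r_{\Gm}\delta(E_{w+r})$ along $\sigma$ is zero.
\end{prop}
\begin{proof}
For $\bE\in \SH(O)$, set $\delta(\bE):=i^*\iHom(\Pi,\bE)\in \SH(k)$.
This is the fiber of the purity transformation $\Sigma^{-2,-1}i^*\bE\to i^!\bE$.
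The functor $\iHom(\Pi,-)$ commutes with $\Omega_{\Gm}$ and filtered colimits, and $i^*$ commutes with spectrification.
Hence $\delta(\one)$ is the spectrification of the $\Gm$-prespectrum $(\delta(E_w))_w$, and we have to show that $\delta(\one)=0$.
We use three results.
\begin{enumerate}
\item[(a)] There is an isomorphism $\MGL/(t_1,t_2,\ldots)\simeq \HZ$ over every scheme \cite[\S 1.2]{BH}. In particular, $\HZ\in\SH(O)$ is cellular.
\item[(b)] Purity holds for motivic cohomology, i.e., $\delta(\HZ)=0$, see \cite{Spi} and \cite[Corollary 8.4]{FS}.
\item[(c)] Purity holds for the $\eta$-inverted sphere over discrete valuation rings of mixed characteristic, i.e., $\delta(\one[\eta^{-1}])=0$, see \cite{Ron}.
\end{enumerate}

The natural map $\delta(\one)\wedge i^*\bE\to \delta(\bE)$ is an isomorphism for spheres, and hence for cellular $\bE$.
So $\delta(\one)\wedge \HZ=0$ and $\delta(\one)[\eta^{-1}]=0$.
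By Lemma \ref{conn.2}(1), $\delta(\one)$ is bounded below for the homotopy $t$-structure.
Suppose that $\delta(\one)/\eta$ has a lowest nonzero homotopy module $M$.
Since $\pi_0\HZ=\KMW_*/\eta$, we get $M/\eta=0$.
But $\eta^2$ kills the homotopy modules of a cofiber of $\eta$, so $M=0$, a contradiction.
Hence $\delta(\one)\simeq \delta(\one)[\eta^{-1}]=0$.
\end{proof}

\begin{lem}
\label{stable.2}
Let $\varphi=\beta$ and $m\geq 2$, or let $\varphi=\delta$ and $m\geq 3$.
Let $c\geq 1-m$, and assume that $\varphi(E_w)$ is $c$-connective for all $w\geq 3$.
If $\cX$ is a pointed simply connected sheaf with $\Sigma^\infty\cX\in \cC^3_{\geq m}$, then the source and target of
\[
\varphi(L\cX)\to \Omega^\infty\varphi(\Sigma^\infty\cX)
\]
are connected, and this map is an isomorphism on $\pi_{m+c}$.
\end{lem}
\begin{proof}
By Proposition \ref{conn.5}, $\varphi(L\cX)$ is the limit of a tower of principal fibrations with base $\Omega^\infty\varphi(D_1)$ and fibers $\Omega^\infty\varphi(D_n)$, $n\geq 2$.
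The spectrum $\varphi(D_n)$ is $(n(m-1)+1+c)$-connective.
This number tends to infinity, and it is at least $m+c+1$ for $n\geq 2$.
\end{proof}

\begin{prop}
\label{stable.3}
We have $\beta(E_w)=0$ for $w\geq 3$.
\end{prop}
\begin{proof}
By Lemma \ref{conn.2}(1), every $\beta(E_w)$ is $(-1)$-connective.
Suppose that $\beta(E_w)$ is $c$-connective for all $w\geq 3$, where $c\geq -1$.
Take $\cX:=S^{w-1}\wedge \Gm^{\wedge w}$.
Theorem \ref{loops.5}(2) for $q=w-1$ says that $\beta(L\cX)\simeq *$.
Lemma \ref{stable.2} with $m=w-1$ then gives $\pi_c\beta(E_w)=0$.
We conclude by induction on $c$.
\end{proof}

\begin{prop}
\label{stable.4}
We have $\delta(E_w)=0$ for $w\geq 3$.
\end{prop}
\begin{proof}
By Lemma \ref{conn.2}(1), every $\delta(E_w)$ is $(-2)$-connective.
Suppose that $\delta(E_w)$ is $c$-connective for all $w\geq 3$, where $c\geq -2$.
We claim that
\begin{equation}
\label{stable.4.1}
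\sigma\colon \pi_c\delta(E_q)\to \pi_c\Omega_{\Gm}\delta(E_{q+1})
\end{equation}
is an isomorphism for every $q\geq 3$.
Granting this, (M3) shows that all transition maps in Proposition \ref{stable.1} are isomorphisms on $\pi_c$ when $w\geq 3$.
So $\pi_c\delta(E_w)=0$, and induction on $c$ finishes the proof.

Set $\cS:=L(\Gm\wedge T^q)$ and $\cW:=\cW_O=\Omega_{\Gm}\cS$.
The sheaf $\cW$ is simply connected.
Indeed, in the tower of Proposition \ref{conn.5}(1) for $\cS$, every $\Omega_{\Gm}D_n$ is $(q-1)$-connective by Lemma \ref{conn.2}(1).
By Theorem \ref{loops.5}(1), the suspension spectra of $T^q$, $\cS$, and $\cW$ all lie in $\cC^3_{\geq q}$.
So Lemma \ref{stable.2} applies to these three spaces with $m=q$.
Together with (M3), it identifies \eqref{stable.4.1} with the effect on $\pi_{q+c}$ of the composite
\[
\delta(LT^q)\xrightarrow{u}\delta(\cW)\to \Omega_{\Gm}\delta(\cS).
\]

By Theorem \ref{loops.5}(3), the cofiber of $\delta(\Sigma^\infty u)$ is $(2q+c)$-connective, and $2q\geq q+2$.
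By Lemma \ref{stable.2}, the first map is thus an isomorphism on $\pi_{q+c}$.

We show that the second map is an isomorphism.
Since $i^!$ commutes with $\Omega_{\Gm}$, we only need to treat the top map of the commutative square of base change morphisms
\[
\begin{tikzcd}
i^*\Omega_T\Omega_{\Gm}\cS\ar[r]\ar[d]&\Omega_{\Gm}i^*\Omega_T\cS\ar[d]
\\
\Omega_Ti^*\Omega_{\Gm}\cS\ar[r]&\Omega_T\Omega_{\Gm}i^*\cS.
\end{tikzcd}
\]
The bottom map is an isomorphism by Theorem \ref{loops.5}(2).
The functor $\beta$ vanishes on $\cC^3$ by Proposition \ref{stable.3}.
So Proposition \ref{conn.5}(2) shows that $i^*\Omega_T\cY\to \Omega_Ti^*\cY$ is an isomorphism for $\cY=\cW$ and $\cY=\cS$.
Hence both vertical maps are isomorphisms, and so is the top map.
\end{proof}

\begin{lem}
\label{stable.5}
Let $D$ be a connective sheaf of spectra, and set $Y:=\Omega^\infty D$.
The cofiber of $\Sigma^\infty Y\to D$ belongs to the localizing subcategory generated by $(\Sigma^\infty Y)^{\wedge n}$, $n\geq 2$.
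\end{lem}
\begin{proof}
The bar construction filters $\Sigma^\infty BY$ with graded pieces $\Sigma^n(\Sigma^\infty Y)^{\wedge n}$, $n\geq 1$.
So the given subcategory contains the cofiber of $\Sigma\Sigma^\infty Y\to \Sigma^\infty BY$, as well as $(\Sigma^\infty BY)^{\wedge n}$ for $n\geq 2$.
Iterate, and use $D\simeq \colim_r\Sigma^{-r}\Sigma^\infty B^rY$.
\end{proof}

\begin{thm}
\label{stable.6}
Every cellular object of $\SHS(O)$ is pure.
\end{thm}
\begin{proof}
The pure spectra form a localizing subcategory, which contains $\cC^3$ by Propositions \ref{stable.3} and \ref{stable.4}.
It remains to treat $E_0$, $E_1$, and $E_2$.
We begin with three examples of pure spectra.

A constant sheaf of spectra has $\Omega_{\Gm}=0$ and $i^!=0$, so it is pure.
This covers $E_0$ and $\Z$.

The sheaf of abelian groups $\Gm$, regarded as a spectrum, is $\A^1$-invariant and stable under base change.
We have $\Omega_T\Gm\simeq \Z[-1]$, generated by the coordinate, and $i^!\Gm\simeq \Z[-1]$, generated by $\pi$.
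So it is pure.

The $K$-theory sheaf $\bK$ is $\A^1$-invariant.
It is locally the group completion of $\coprod_nB\GL_n$, so it is stable under base change.
Multiplication by the Koszul complex of the coordinate gives $\bK\simeq \Omega_T\bK$, whence $\beta(\bK)=0$.
The map $\bK\simeq\Omega_T\bK\to i_*i^!\bK$ is multiplication by the class of $O/\pi$.
Under the d\'evissage isomorphism $i^!\bK\simeq \bK$ of \cite{Qui}, it becomes restriction to the special fiber, by the projection formula.
So $\delta(\bK)=0$.

Since $\pi_0\bK=\Z$ and $\pi_1\bK=\Gm$, the cover $D:=\tau_{\geq 2}\bK$ is $\A^1$-invariant and pure.
On stalks, $B\SL\to \Omega^\infty D$ is the plus construction, so it is a stable equivalence.
For $n\geq 2$, we have a motivic equivalence $B\SL_{n-1}\simeq (\A^n-0)_{h\SL_n}$.
Hence the cofiber of $B\SL_{n-1}\to B\SL_n$ is the geometric realization of $T^n\wedge (\SL_n^{\bullet})_+$.
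It is stably in $\cC^n$, as $\SL_n$ is cellular by the Bruhat decomposition.
For $n=2$, we have $\SL_2\simeq S^1\wedge\Gm^{\wedge 2}$, so the quotient of this realization by $T^2$ is stably in $\cC^4$.
Therefore the cofiber of $\Sigma^\infty T^2\to \Sigma^\infty B\SL$ lies in $\cC^3$.
By Lemma \ref{stable.5}, so does the cofiber of $\Sigma^2E_2=\Sigma^\infty T^2\to D$.
Hence $E_2$ is pure.

Finally, the cofiber of $E_1\to \Gm$ lies in $\cC^2$ by Lemma \ref{stable.5}, so $E_1$ is pure.
\end{proof}

\section{Purity for motivic spaces}
\label{main}

We can now prove the unstable theorem and derive its consequences.

\begin{thm}
\label{main.1}
Every simply connected cellular motivic space $\cX$ over $O$ is pure, and the square \eqref{intro.2.1} is cartesian for every smooth $O$-scheme $X$.
\end{thm}
\begin{proof}
Choose a simply connected sheaf representing $\cX$, and form the tower $\cT_n$ of Proposition \ref{conn.5}.
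Consider the two natural transformations of Definition \ref{intro.1}, together with
\begin{equation}
\label{main.1.1}
\cY\to j_*j^*\cY\times_{i_*i^*j_*j^*\cY}i_*i^*\cY.
\end{equation}
By Proposition \ref{conn.5}(2), their sources and targets commute with $\Omega^\infty$ on $D_1$ and on $\Sigma D_n$.
They also preserve the fiber sequences $\cT_n\to \cT_{n-1}\to \Omega^\infty\Sigma D_n$ and the limit of the tower.
The spectra $D_n$ are cellular, so they are pure by Theorem \ref{stable.6}.
The map \eqref{main.1.1} is an isomorphism for every spectrum, by the localization theorem.
Hence all three transformations are isomorphisms on every $\cT_n$, and so on $\cX$.

Thus $\cX$ is pure.
The resulting isomorphism $i^*j_*j^*\cX\simeq (i^*\cX)^{\Gm}$ is compatible with the maps from $i^*\cX$.
Evaluating \eqref{main.1.1} on $X$ gives the claim about \eqref{intro.2.1}.
\end{proof}

\begin{exm}
\label{main.2}
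The theorem applies to $S^a\wedge\Gm^{\wedge b}$ for $a\geq 2$ and $b\geq 0$, and in particular to $\A^n-0$ for $n\geq 3$.

Let $G$ be split semisimple simply connected.
Over a local ring, $G$ is generated by its root subgroups, so $LG$ is connected.
Hence $BG$ is motivically equivalent to the simply connected sheaf $B(LG)$.
The Bruhat decomposition filters $G$ by open subschemes, whose successive quotients are Thom spaces of trivial bundles on products of tori and affine spaces.
So $\Sigma^\infty G$ is cellular, and so is $\Sigma^\infty BG$ by the bar construction.
Thus the theorem applies to $BG$.
Taking loops, we see that the square \eqref{intro.2.1} exists and is cartesian for $G$ as well, and in particular for $\A^2-0\simeq \SL_2$.
\end{exm}

\begin{cor}
\label{main.3}
Let $\cX$ be a simply connected cellular motivic space over $O$.
Then $i^!\cX\simeq \Omega_Ti^*\cX$.
For every smooth $O$-scheme $X$ and every smooth closed subscheme $Z$ of $X_k$, there is a fiber sequence
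\[
\cX(\Th(\rN_Z X))\to \cX(X)\to \cX(X-Z),
\]
whose first term is the space of pointed maps $\Th(\rN_Z X)\to i^*\cX$.
\end{cor}
\begin{proof}
By \eqref{intro.2.1}, $i^!\cX$ is the fiber of $i^*\cX\to (i^*\cX)^{\Gm}$, which is $\Omega_Ti^*\cX$.
The fiber of $\cX(X)\to \cX(X-Z)$ is the fiber of $(i^!\cX)(X_k)\to (i^!\cX)(X_k-Z)$.
By homotopy purity over $k$, this is the space of pointed maps from $T\wedge \Th(\rN_Z X_k)\simeq \Th(\rN_Z X)$ to $i^*\cX$.
\end{proof}

For a scheme $Y$, we write $\pi_{a,b}\cX(Y):=[S^a\wedge \Gm^{\wedge b}\wedge Y_+,\cX]$.

\begin{cor}
\label{main.4}
Let $R$ be a Dedekind domain whose fraction field $F$ has characteristic $0$, and whose residue fields at maximal ideals are perfect of positive characteristic.
Let $\cX$ be a simply connected cellular motivic space over $R$, and let $X$ be a smooth $R$-scheme.
Then there is a fiber sequence
\[
{\prod_{\fp}}'\,(\Omega_T\cX_{R/\fp})(X_{R/\fp})\to \cX(X)\to \cX(X_F),
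\]
where $\prod'$ is the colimit of the finite products.
For every $b\geq 0$, there is a long exact sequence
\[
\cdots\to \pi_{a,b}\cX(X)\to \pi_{a,b}\cX(X_F)\to \bigoplus_{\fp}\pi_{a,b+1}\cX(X_{R/\fp})\to \pi_{a-1,b}\cX(X)\to\cdots.
\]
For $\cX=BG$ as in Example \ref{main.2}, the space $\Omega_T\cX_{R/\fp}$ is the affine Grassmannian $\Gr_G$ over $R/\fp$.
\end{cor}
\begin{proof}
Let $I$ be a finite set of maximal ideals, and let $X_I$ be the union of the fibers over $I$.
By excision, the fiber of $\cX(X)\to \cX(X-X_I)$ is the product over $\fp\in I$ of the corresponding fibers over $R_\fp$.
Corollary \ref{main.3} computes these.
Taking the colimit over $I$ gives the fiber sequence.
It is natural in $X$, so we can apply $\Omega_{\Gm}^b$ to obtain the long exact sequence.
Over a field, we have $\Omega_TLBG\simeq \Omega_{\Gm}LG$ by (M2), and this is $L\Gr_G$ by \cite[Theorem 15]{Bac}.
\end{proof}

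For a ring $A$, let $\mathcal{V}_n(A)$ be the set of isomorphism classes of \emph{oriented} projective $A$-modules of rank $n$, i.e., those equipped with a trivialization of the determinant.

\begin{cor}
\label{main.6}
Let $A$ be a smooth $O$-algebra, and let $n\geq 2$.
There is a map
\[
\mathrm{sp}\colon \mathcal{V}_n(A[1/\pi])\to \mathcal{V}_n((A/\pi)[t^{\pm 1}]),
\]
natural in $A$, with the following properties.
\begin{enumerate}
\item[\textup{(1)}] For $M\in \mathcal{V}_n(A[t^{\pm 1}])$, we have $\mathrm{sp}(M|_{t=\pi})=M/\pi M$.
\item[\textup{(2)}] Two classes $P\in \mathcal{V}_n(A[1/\pi])$ and $P_0\in \mathcal{V}_n(A/\pi)$ are the restrictions of a common class in $\mathcal{V}_n(A)$ if and only if $\mathrm{sp}(P)=P_0[t^{\pm 1}]$.
\end{enumerate}
\end{cor}
\begin{proof}
On smooth algebras over $O$, $K$, or $k$, the functor $\mathcal{V}_n$ agrees with $\pi_0(LB\SL_n)(-)$ by \cite[\S 4.1]{AHW}.
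Property (1) holds by the definition of $\mathrm{sp}$.
Property (2) follows from \eqref{intro.2.1}, since $\pi_0$ of a homotopy pullback surjects onto the pullback of the sets $\pi_0$.
\end{proof}

\begin{rmk}
\label{main.5}
The four corners of \eqref{intro.2.1} commute with filtered colimits of algebras.
By Popescu's desingularization theorem, the square is therefore cartesian for $X=\Spec(A)$ whenever $A$ is a regular noetherian flat $O$-algebra with $A/\pi$ regular.
This includes all unramified regular local rings of mixed characteristic.

Purity fails for general motivic spaces, and either morphism in Definition \ref{intro.1} can be responsible.
The simply connected space $\cX=S^2\wedge\Spec(K)_+$ has $i^*\cX\simeq *$ and $i^*j_*j^*\cX\simeq S^2$, so cellularity cannot be dropped.
If $\cX$ is the N\'eron model of an elliptic curve with split multiplicative reduction, then $\Omega_{\Gm}\cX\simeq *$, whereas $\Omega_{\Gm}i^*\cX\simeq \Z$.
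\end{rmk}

\end{document}
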